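\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Sz}{\mathcal{S}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\bp}{\bar\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\erfc}{\operatorname{erfc}}
\newcommand{\re}{\operatorname{Re}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\begin{document}
\title[Coulomb gas ensembles on a general archipelago]{Determinantal Coulomb gas ensembles on a general archipelago: complete asymptotics of the correlation kernel}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study determinantal Coulomb gases whose droplets have any number of components, with no symmetry assumption. The potential is real-analytic near a regular boundary, and point charges and outpost curves are allowed. In the macroscopic scale, we expand the correlation kernel to all orders in $1/N$ in a fixed neighbourhood of a component of the complement of the droplet. The leading term is the Szeg\H{o} kernel of a Hardy space of multivalued functions, whose character is $N$ times the vector of masses of the islands. A second expansion, of error function type, covers the diagonal and the microscopic scale. As consequences, we identify the $\sqrt N$ correction to the edge density and obtain Widom type asymptotics for the planar orthogonal polynomials. The proofs rest on a contour deformation in the tangential variable.
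\end{abstract}

\maketitle

\section{Introduction and main results}

Let $Q:\C\to\R\cup\{+\infty\}$ be an external potential and let $\omega\ge0$ be a fixed measurable weight. The subject of this paper is the system of $N$ points with law
\begin{equation}\label{Gibbs}
\frac1{Z_N}\prod_{j>k}|z_j-z_k|^2\prod_{j=1}^N\omega(z_j)e^{-NQ(z_j)}\,dA(z_j),\qquad dA(z):=\frac{d^2z}{\pi}.
\end{equation}
The choice $\omega=1$ gives the random normal matrix model, and a factor $|z-a|^{2c}$ in $\omega$ inserts a point charge at $a$. Write $p_{j,N}(z)=\varkappa_{j,N}z^j+\cdots$, with $\varkappa_{j,N}>0$, for the orthonormal polynomials in $L^2(\omega e^{-NQ}dA)$, and put
\[
k_N(z,w):=\sum_{j=0}^{N-1}p_{j,N}(z)\overline{p_{j,N}(w)},\qquad
K_N(z,w):=\sqrt{\omega(z)\omega(w)}\,e^{-\frac N2(Q(z)+Q(w))}k_N(z,w).
\]
All correlation functions of \eqref{Gibbs} are determinants built from $K_N$. For large $N$ the points fill a compact set $S$, the droplet, and one can study $K_N$ near $\partial S$ on a \textbf{microscopic} or a \textbf{macroscopic} scale.

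\medskip

On the microscopic scale, the leading order is understood. Hedenmalm and Wennman \cite{HW1} proved convergence to the error function kernel when the boundary is one analytic curve, and Cronvall and Wennman \cite{CW} extended this to droplets with several components. The next term of the density has order $\sqrt N$. It was found for the elliptic Ginibre ensemble in \cite{LR}, for connected droplets in \cite{Ch,Am}, and for radial potentials with gaps in \cite{ACC}. A global expansion of the kernel is the goal of the programme described in \cite{HW3}.

\medskip

On the macroscopic scale, the topology matters already in the leading term. For connected droplets, Ameur and Cronvall \cite{AC} showed that the correlations along the outer boundary are given by a Szeg\H{o} kernel. Their error is $O(N^{-\beta})$ for $\beta<1/4$, and the points may enter the droplet to a depth $O(\sqrt{\log\log N/N})$. Complete expansions were obtained in \cite{HW2} when one point is fixed in a simply connected component of the complement, and finer results for the elliptic Ginibre ensemble are in \cite{ADM}.

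Beyond this setting, we know of Szeg\H{o} type asymptotics at soft edges in three situations. Byun and Yang \cite{BY} treated the lemniscate archipelago
\begin{equation}\label{lemn}
Q(z)=\tfrac1d|z^d-a|^2,\qquad\omega(z)=|z|^{2c},\qquad a>1,\quad c>-1,
\end{equation}
for $N$ divisible by $d$, using a Christoffel--Darboux identity and a Riemann--Hilbert problem. Ameur, Charlier and Cronvall \cite{ACC} treated annular gaps of radial potentials. Most recently, Ameur and Jahic \cite{AJ} allowed a connected droplet to be surrounded by an outpost curve, under two compatibility conditions and again with error $O(N^{-\beta})$. They raise the problems of finding the correlations for non-radial gaps and of identifying the $\sqrt N$ term of the edge density in the presence of an outpost.

Here we remove the symmetry and compatibility conditions, allow any number of islands, and expand the kernel to all orders in a neighbourhood that does not shrink with $N$. In particular, we solve both of these problems.

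\subsection{Main results}

We assume that $Q$ is lower semicontinuous and finite on some open set, and that $\liminf_{z\to\infty}Q(z)/\log|z|^2>1$. Let $\sigma$ be the equilibrium measure and $S$ its support, and assume that $Q$ is $C^2$ near $S$. Then $d\sigma=\Delta Q\,1_S\,dA$, where $\Delta=\partial\bp$. For a suitable constant $\ell$, the function
\[
\check Q(z):=\ell+\int\log|z-\zeta|^2\,d\sigma(\zeta)
\]
satisfies $\check Q=Q$ on $S$ and $\check Q\le Q$ almost everywhere, see \cite{ST}. It is subharmonic and $C^1$ with bounded gradient, and $e^{\check Q}\asymp1+|z|^2$.

Fix a component $U$ of $\widehat\C\setminus S$, bounded or not. Our standing assumptions are the following.
\begin{itemize}
\item[(A1)] $\Gamma:=\partial U$ consists of disjoint regular analytic Jordan curves $\Gamma_1,\dots,\Gamma_d$, and $U\cup S$ is a neighbourhood of $\overline U$.
\item[(A2)] The outpost $\Lambda:=\{z\in U\cap\C:Q(z)\le\check Q(z)\}$ is empty or consists of finitely many disjoint regular analytic Jordan curves.
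\item[(A3)] Near $\Sigma:=\Gamma\cup\Lambda$, both $Q$ and $\omega$ are real-analytic, $\Delta Q>0$ and $\omega>0$.
\item[(A4)] $\int_\C\omega e^{-N_0(Q-\check Q)}\,dA<\infty$ for some $N_0$.
\end{itemize}
The conditions on $\omega$ hold for any finite set of point charges of strengths $>-1$ placed off $\Sigma$.

Orient $\Gamma$ with $U$ on its left. Let $D_k$ be the component of $\widehat\C\setminus\overline U$ bounded by $\Gamma_k$, and set
\[
\tau:=(\sigma(D_1),\dots,\sigma(D_d)),\qquad\T:=\{\alpha\in(\R/\mathbb Z)^d:\alpha_1+\dots+\alpha_d=0\}.
\]
Thus $N\tau$ defines a point of $\T$. A multivalued holomorphic function has \emph{character} $\alpha\in\T$ if continuation along $\Gamma_k$ multiplies it by $e^{2\pi i\alpha_k}$. Following Widom \cite{Wi}, let $H^2_\alpha$ be the space of such functions $f$ on $U$ for which $|f|^2$ has a harmonic majorant. If $\infty\in U$, we also require $f(\infty)=0$. We use the squared norm
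\begin{equation}\label{Hnorm}
\int_\Sigma|f|^2\frac{\omega}{\sqrt{\Delta Q}}\,|dz|,
\end{equation}
and denote the reproducing kernel by $\Sz_\alpha(z,w)$.

Let $V$ be the harmonic continuation of $\check Q|_{U\cap\C}$ across $\Gamma$, and let $g$ be a multivalued holomorphic function with $2\re g=V$. Since $g'(z)=\int(z-\zeta)^{-1}d\sigma(\zeta)$ in $U$, the function $e^{Ng}$ has character $-N\tau$. Hence $e^{Ng}f$ is single-valued for $f\in H^2_{N\tau}$.

\begin{thm}\label{T1}\textup{\textbf{(Macroscopic asymptotics of a general archipelago)}}
There is an open set $\Omega$, independent of $N$ and containing $(\overline U\times\overline U)\setminus\{(p,p):p\in\Gamma\}$, such that for every $M\ge1$,
\begin{equation}\label{main1}
k_N(z,w)=\sqrt{2\pi N}\,e^{N(g(z)+\overline{g(w)})}\Big(\sum_{j=0}^{M-1}\frac{\Sz_{j,N\tau}(z,w)}{N^j}+O(N^{-M})\Big)
\end{equation}
uniformly on compact subsets of $\Omega$. Here $\Sz_{0,\alpha}=\Sz_\alpha$. The kernels $\Sz_{j,\alpha}$ are holomorphic in $(z,\bar w)$, have the same multipliers as $\Sz_\alpha$, and are locally bounded on $\Omega$ uniformly in $\alpha\in\T$.
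\end{thm}

The coefficients are determined by the recursion \eqref{rec} below. For distinct $z,w\in\Sigma$, on the same curve or not, the theorem gives
\[
|K_N(z,w)|=\sqrt{2\pi N\omega(z)\omega(w)}\;|\Sz_{N\tau}(z,w)|+O(N^{-1/2}).
\]
It was suggested in \cite{BY} that oscillating functions of theta type may enter the subleading terms. In fact the leading term already oscillates, through $N\tau$ modulo $1$; for the relation between Szeg\H{o} kernels and theta functions, see \cite[Chapter VI]{Fay}. In Appendix~\ref{App} we evaluate $\Sz_{N\tau}$ for \eqref{lemn}. This recovers the formula of \cite[Theorem 1.3]{BY} near $\overline U$ and extends it to all $N$. For $d=1$, $\Lambda=\emptyset$ and $\omega=1$, Theorem~\ref{T1} improves both the error and the range in \cite{AC}.

Our second result covers the pairs left out of $\Omega$. For a real-analytic function $\phi$, we write $\phi(z,w)$ for its polarisation, which is holomorphic in $(z,\bar w)$ near the diagonal and satisfies $\phi(z,z)=\phi(z)$. Let $\xi$ be the real-analytic square root of $Q-V$ near $\Gamma$ that is positive in $U$.

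\begin{thm}\label{T2}\textup{\textbf{(Uniform asymptotics near the boundary diagonal)}}
In a fixed neighbourhood of $\{(p,p):p\in\Gamma\}$ we have, uniformly and for every $M\ge1$,
\begin{equation}\label{main2}
\begin{split}
k_N(z,w)&=\frac N2\,b_N(z,w)\,e^{NQ(z,w)}\erfc\big(\sqrt N\,\xi(z,w)\big)\\
&\quad+\sqrt{2\pi N}\,e^{NV(z,w)}\Big(\sum_{j=0}^{M-1}\frac{T_{j,N\tau}(z,w)}{N^j}+O(N^{-M})\Big).
\end{split}
\end{equation}
Here $b_N$ is the local Bergman amplitude of Lemma~\ref{Lberg}, which has a complete expansion in $1/N$ with leading term $\Delta Q(z,w)/\omega(z,w)$. The $T_{j,\alpha}$ are holomorphic in $(z,\bar w)$ and bounded uniformly in $\alpha$. With the same branch in both variables, $T_{0,\alpha}$ is the continuation of
\begin{equation}\label{T0}
\Sz_\alpha(z,w)-\frac{\Delta Q(z,w)}{2\sqrt2\,\pi\,\omega(z,w)\,\xi(z,w)}.
\end{equation}
\end{thm}

For the Ginibre ensemble, \eqref{main2} is Temme's uniform expansion of the incomplete gamma function \cite{Te}. Together, Theorems~\ref{T1} and \ref{T2} describe the kernel in a full neighbourhood of $\overline U\times\overline U$. On the scale $N^{-1/2}$, the first term of \eqref{main2} gives the soft edge limit of \cite{HW1,BY,CW}, and Taylor expansion gives all its corrections. We record the first correction to the density.

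For $p\in\Gamma$, let $\mathrm n$ be the unit normal pointing into $U$. Let $\kappa$ be the curvature at $p$, signed so that $\kappa=1$ when $U$ is the exterior of the unit disc. Put $\lambda:=\partial_{\mathrm n}\log\Delta Q(p)$ and
\begin{equation}\label{Theta}
\Theta_\alpha(p):=\frac\kappa4+\lim_{s\downarrow0}\Big(\frac{2\pi\,\omega(z)\Sz_\alpha(z,z)}{\sqrt{\Delta Q(z)}}\Big|_{z=p+s\mathrm n}-\frac1{2s}\Big).
\end{equation}

\begin{thm}\label{T3}\textup{\textbf{(Subleading term of the edge density)}}
The limit \eqref{Theta} exists. Let $z=p+t\,\mathrm n/\sqrt{2N\Delta Q(p)}$. Then, uniformly for $p\in\Gamma$ and bounded real $t$,
\[
K_N(z,z)=N\Delta Q(p)\frac{\erfc t}2+\sqrt{N\Delta Q(p)}\;C_N(p,t)+O(1),
\]
where
\[
C_N(p,t)=\frac{\lambda\,t\erfc t}{2\sqrt2}+\frac{e^{-t^2}}{\sqrt{2\pi}}\Big(\frac{\kappa(t^2-2)-\lambda(t^2+1)}6+\Theta_{N\tau}(p)\Big).
\]
\end{thm}

Thus the other islands and the outposts are felt only through $\Theta_{N\tau}(p)$. At the outer boundary of a radial droplet with $\omega=1$ and $\Lambda=\emptyset$, one finds $\Theta=-\lambda/4$, in agreement with \cite{ACC}. (That paper needs only $C^6$ potentials and has error $O(\log^4N)$.)

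Finally, suppose that $\infty\in U$. Fix a sheet near $\infty$ and normalise $g(z)=\log z+\ell/2+o(1)$ there. Let $F_\alpha$ be the unit vector of $H^2_\alpha$ for which $\nu_\alpha:=\lim_{z\to\infty}zF_\alpha(z)$ is positive and maximal.

\begin{thm}\label{T4}\textup{\textbf{(Widom type asymptotics of the orthogonal polynomials)}}
For every $M\ge1$, uniformly in a fixed neighbourhood of $\overline U$,
\[
p_{N-1,N}(z)=(2\pi N)^{1/4}e^{Ng(z)}\Big(F_{N\tau}(z)+\sum_{j=1}^{M-1}\frac{F_{j,N\tau}(z)}{N^j}+O(N^{-M})\Big),
\]
where the $F_{j,\alpha}$ are holomorphic with character $\alpha$ and bounded uniformly in $\alpha$. Moreover, $\varkappa_{N-1,N}=(2\pi N)^{1/4}e^{N\ell/2}(\nu_{N\tau}+O(1/N))$.
\end{thm}

This is the counterpart for disconnected droplets of the expansion in \cite{HW1}, and for planar varying weights of Widom's theorem on systems of curves \cite{Wi}. For the model \eqref{lemn}, strong asymptotics were obtained in \cite{BGM,LY}.

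\subsection{Outline of the proofs}

We work with the kernel directly and never sum orthogonal polynomials. There are four steps.
\begin{itemize}
\item We replace polynomials by holomorphic functions near $\overline U$, with an exponentially small error (Lemma~\ref{Lred}). As in \cite{HW1,HW2}, this uses a cut-off and a $\bp$-estimate. In the resulting model, $N$ and $\alpha$ are independent parameters.
\smallskip
\item We expand the model kernel for $z,w$ in one small disc in $U$ (Lemma~\ref{Lint}). The use of Laplace's method and Hardy space projections follows the idea of \cite{HW1,HW2}.
\smallskip
\item We show that, apart from the local Bergman kernel, the model kernel is bounded by a power of $N$ in a \emph{fixed} neighbourhood of $\overline U\times\overline U$ (Lemma~\ref{Lpoly}). This is the main step. We compare the orthogonal projection with the Cauchy projection, in the spirit of Kerzman and Stein \cite{KS}, and control the difference by moving the tangential variable into the complex plane.
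\smallskip
\item The three circles theorem then carries the expansion from the small disc to the whole neighbourhood (Lemma~\ref{Lprop}).
\end{itemize}

Section~\ref{S2} deduces the theorems from Proposition~\ref{P}, which is proved in Section~\ref{S3}. The lemniscate model is worked out in Appendix~\ref{App}.

\section{Proofs of main results}\label{S2}

Four small parameters $r,\eps,\eta,\eta'$ will be fixed, in this order. Positive constants $c,C$ may change from line to line and may depend on the parameters already fixed. They never depend on $N$ or $\alpha$, and $N$ is always large.

\subsection{Collar coordinates and the model kernel}

Choose finite points $\zeta_k\in D_k$. Represent $\alpha\in\T$ by $\alpha_2,\dots,\alpha_d\in[0,1)$ and put
\[
E(z)\equiv E_\alpha(z):=\prod_{k=2}^d\Big(\frac{z-\zeta_1}{z-\zeta_k}\Big)^{\alpha_k}.
\]
This function has character $\alpha$, and $c\le|E|\le C$ near $\overline U$. Hence $H^2_\alpha=EH^2_0$, where $H^2_0$ consists of single-valued functions. Consequently
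\begin{equation}\label{s0}
\Sz_\alpha(z,w)=E(z)\overline{E(w)}\,s_0(z,w),
\end{equation}
where $s_0$ is the reproducing kernel of $H^2_0$ for the inner product
\[
(f,F)_\mu:=\int_\Sigma f\bar F\mu\,|dz|,\qquad\mu:=\frac{\omega|E|^2}{\sqrt{\Delta Q}}.
\]

Parametrise each curve of $\Sigma$ by arclength, $x\mapsto\gamma(x)$, respecting the orientation of $\Gamma$. The periodic map $\gamma$ extends conformally to a strip, and we use $x+iy$ as a coordinate near the curve. Near $\Gamma$, the domain $U$ is $\{y>0\}$. Let $\Sigma^t$ and $\Gamma^t$ be the unions of the collars $\{|y|<t\}$ around the curves of $\Sigma$ and of $\Gamma$, and let $U^t:=U\cup\Gamma^t$. In local computations we identify a point $z$ with its coordinate $x(z)+iy(z)$.

Put $R:=Q-V$. This function and its gradient vanish on $\Sigma$. On $\Gamma$ this holds because $\check Q$ is $C^1$ and equals $Q$ on $S$, and on $\Lambda$ because $R$ has a minimum there. Since $\Delta R=\Delta Q$, we get
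\[
R=y^2\varrho,\qquad\varrho|_\Sigma=2\Delta Q,\qquad R(z,w)=\Big(\frac{z-\bar w}{2i}\Big)^2\varrho(z,w),
\]
with $\varrho$ real-analytic. We also write $m_0:=\omega|\gamma'|^2$ and $m:=m_0|E|^2$.

Choose $r$ so small that the following hold. Each curve is longer than $20r$, and the closed collars $\{|y|\le10r\}$ are embedded, disjoint and free of the points $\zeta_k$. The function $V$ is defined on them, and $U^{10r}\setminus U\subset S$. On every bidisc $|z-x_0|,|w-x_0|\le10r$ with $x_0$ real, the polarisations of $\varrho$ and $\log m_0$ exist, and
\begin{equation}\label{pos}
\re\varrho(z,w)\ge c,\qquad\re\partial_z\bp_wR(z,w)\ge c.
\end{equation}
On these bidiscs, the two inequalities imply respectively
\begin{align}
\re R(z,w)&\le C\big(y(z)+y(w)\big)^2-c\big(x(z)-x(w)\big)^2,\label{R1}\\
2\re R(z,w)&\le R(z)+R(w)-c|z-w|^2.\label{R2}
\end{align}
Fix $\eps\le r/10$ such that the right-hand side of \eqref{R1} is bounded by a negative constant when $|y(z)+y(w)|\le5\eps$ and $|x(z)-x(w)|\ge r$.

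The \emph{model space} $\HH=\HH_{N,\alpha}$ consists of the holomorphic functions on $U^\eps$, vanishing at $\infty$ if $\infty\in U$, which have finite norm for
\begin{equation}\label{ip}
\langle f,F\rangle:=\sqrt{2\pi N}\int_{\Sigma^\eps}f\bar F\,\omega|E|^2e^{-NR}\,dA=\int_{\Sigma^\eps}f\bar F\,W\,dx\,dy,\qquad W:=\sqrt{\frac{2N}\pi}\,m\,e^{-NR}.
\end{equation}
By the maximum principle, $\HH$ is a Hilbert space with a reproducing kernel $\KK=\KK_{N,\alpha}$. We use the notation \eqref{ip} for arbitrary functions on $\Sigma^\eps$.

\begin{lem}\label{Lpt}
For $f\in\HH$ and $z\in\Sigma^{\eps/2}$, we have $|f(z)|\le CN^{1/4}e^{NR(z)/2}\|f\|$. For $0\le t<\eps/2$ and $z\in\overline{U^t}$,
\begin{equation}\label{pt}
|f(z)|\le CN^{1/4}e^{Ct^2N}\|f\|,\qquad\|\KK(\cdot,z)\|\le CN^{1/4}e^{Ct^2N}.
\end{equation}
In particular, $|\KK|\le C\sqrt N$ on $\overline U\times\overline U$.
\end{lem}

\begin{proof}
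On the disc $|\zeta-z|<N^{-1/2}$ we have $R(\zeta)=R(z)+2\re(\partial R(z)(\zeta-z))+O(1/N)$. The first claim is the sub-mean value inequality for $|f(\zeta)e^{-N\partial R(z)(\zeta-z)}|^2$ on this disc. Using it on $\partial U^t$ and applying the maximum principle gives \eqref{pt}.
\end{proof}

\subsection{Fine asymptotic behaviour of the model kernel}

With $b_N$ as in Theorem~\ref{T2} and a local branch of $E$, set
\begin{equation}\label{B}
B(z,w):=\sqrt{\frac N{2\pi}}\,\frac{b_N(z,w)}{E(z)\overline{E(w)}}\,e^{NR(z,w)}.
\end{equation}

\begin{prop}\label{P}
The following statements hold uniformly in $\alpha\in\T$, for every $M\ge1$. The coefficients $s_j,t_j$ depend on $\alpha$ but not on $N$. They are holomorphic in $(z,\bar w)$ and locally bounded uniformly in $\alpha$.
\begin{enumerate}
\item[(i)] $\KK=\sum_{j<M}N^{-j}s_j+O(N^{-M})$ locally uniformly in a fixed open set containing $(\overline U\times\overline U)\setminus\{(p,p):p\in\Gamma\}$. The leading term $s_0$ is that of \eqref{s0}.
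\item[(ii)] $\KK=\frac12B\erfc(\sqrt N\xi)+\sum_{j<M}N^{-j}t_j+O(N^{-M})$ uniformly in a fixed neighbourhood of $\{(p,p):p\in\Gamma\}$, and $E(z)\overline{E(w)}t_0(z,w)$ is the continuation of \eqref{T0}.
\item[(iii)] There is $\eta\in(0,\eps/4)$ such that, for all small $\eta'>0$,
\[
|\KK(z,w)|^2e^{-NR(z)}\le Ce^{-cN},\qquad z\in U^\eta\setminus U^{\eta/2},\quad w\in U^{\eta'}.
\]
\end{enumerate}
\end{prop}

\subsection{Reduction to the model kernel}

In the rest of this section $\alpha=N\tau$. The function $\Phi:=e^{Ng}E$ is then single-valued, holomorphic and zero-free in $U^\eps\cap\C$. It has a pole of order $N$ at $\infty$ if $\infty\in U$. Define
\[
\widehat\KK(z,w):=\frac{k_N(z,w)}{\sqrt{2\pi N}\,\Phi(z)\overline{\Phi(w)}}.
\]

\begin{lem}\label{Lred}
If $\eta'$ is small, then $\widehat\KK=\KK+O(e^{-cN})$ uniformly on $U^{\eta'}\times U^{\eta'}$.
\end{lem}

\begin{proof}
Write $\|P\|_*^2:=\sqrt{2\pi N}\int_\C|P|^2\omega e^{-NQ}dA$. Then $\widehat\KK$ is the reproducing kernel of the space $\{P/\Phi:\deg P<N\}$ with the norm $\|P\|_*$. This space lies in $\HH$, and $\|P/\Phi\|\le\|P\|_*$. A contractive inclusion makes the difference $\KK-\widehat\KK$ a positive semidefinite kernel \cite{Ar}. By the Cauchy--Schwarz inequality for that kernel, it suffices to prove
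\begin{equation}\label{low}
\widehat\KK(w,w)\ge\KK(w,w)-Ce^{-cN},\qquad w\in U^{\eta'}\cap\C.
\end{equation}

Let $F:=\KK(\cdot,w)$. Take a smooth $0\le\chi\le1$, supported in $U^\eta$ and equal to $1$ on $U^{\eta/2}$. By (A2), lower semicontinuity and the growth of $Q$, we have $R\ge c$ on $U\setminus\Sigma^\eps$. So (A4) and \eqref{pt} with $t=0$ give
\begin{equation}\label{cut}
\|\chi\Phi F\|_*\le(1+Ce^{-cN})\|F\|.
\end{equation}
The function $\varphi:=\Phi F\bp\chi$ is supported in $U^\eta\setminus U^{\eta/2}$, where $\check Q=Q$. By Proposition~\ref{P}(iii), $\int|\varphi|^2e^{-N\check Q}dA\le Ce^{-cN}$.

H\"ormander's theorem \cite[Theorem 4.4.2]{Ho} states that for subharmonic $\phi$ on $\C$ there is a solution of $\bp u=\varphi$ with $\int|u|^2e^{-\phi}(1+|z|^2)^{-2}dA\le\int|\varphi|^2e^{-\phi}dA$. We take $\phi=(N-2)\check Q$. Since $e^{\check Q}\asymp1+|z|^2$, we obtain
\begin{equation}\label{uL2}
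\int_\C|u|^2e^{-N\check Q}\,dA\le Ce^{-cN}.
\end{equation}
Near $\infty$ the function $u$ is holomorphic, and \eqref{uL2} forces $u=O(|z|^{N-2})$. Thus the entire function $P:=\chi\Phi F-u$ is a polynomial of degree less than $N$.

The set $(\C\setminus\Sigma^\eps)\cup(U^{\eta/4}\cap\C)$ has positive distance from the support of $\varphi$. Apply the sub-mean value inequality to $|u|^2$ on discs of a small fixed radius $\delta$ centred in this set. As $\check Q$ is Lipschitz, $e^{-N\check Q}$ varies by at most a factor $e^{C\delta N}$ on such a disc. For small $\delta$, \eqref{uL2} therefore gives $|u|^2e^{-N\check Q}\le Ce^{-cN}$ on the whole set.

We use this bound and (A4) off $\Sigma^\eps$, and \eqref{uL2} on $\Sigma^\eps$, where $\omega$ is bounded. The result is $\|u\|_*\le Ce^{-cN}$. For $\eta'\le\eta/4$ we also get $|u(w)/\Phi(w)|\le Ce^{-cN+C\eta'^2N}$, because $\check Q-V\le C\eta'^2$ on $U^{\eta'}$. Now $F(w)=\|F\|^2=\KK(w,w)$, so \eqref{cut} and \eqref{pt} yield
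\[
\widehat\KK(w,w)\ge2\re\frac{P(w)}{\Phi(w)}-\|P\|_*^2\ge\KK(w,w)-Ce^{-cN+C\eta'^2N}.
\]
The constants do not depend on $\eta'$, and \eqref{low} follows when $\eta'$ is small.
\end{proof}

\subsection{Proofs of Theorems~\ref{T1} and \ref{T2}}

\begin{proof}[Proof of Theorems~\ref{T1} and \ref{T2}]
Intersect the sets in Proposition~\ref{P}(i) and (ii) with $U^{\eta'}\times U^{\eta'}$. The proposition is uniform in $\alpha$, so it applies with $\alpha=N\tau$, and Lemma~\ref{Lred} allows us to replace $\KK$ by $\widehat\KK$. Multiply by $\sqrt{2\pi N}\Phi(z)\overline{\Phi(w)}$. Near the diagonal, $g(z)+\overline{g(w)}=V(z,w)=Q(z,w)-R(z,w)$. We obtain \eqref{main1} and \eqref{main2} with $\Sz_{j,\alpha}=E(z)\overline{E(w)}s_j$ and $T_{j,\alpha}=E(z)\overline{E(w)}t_j$.
\end{proof}

\subsection{Proofs of Theorems~\ref{T3} and \ref{T4}}

\begin{proof}[Proof of Theorem~\ref{T3}]
On the diagonal, Theorem~\ref{T2} reads
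\begin{equation}\label{dens}
K_N(z,z)=\frac{N\Delta Q(z)}2\erfc(\sqrt N\xi(z))+\sqrt{2\pi N}\,\omega(z)e^{-N\xi(z)^2}T_{0,N\tau}(z,z)+O(1).
\end{equation}
Put $q:=\Delta Q(p)$ and $z=p+s\mathrm n$, and write $R(z)=2qs^2+R_3s^3+O(s^4)$. Tangential derivatives of $R$ are $O(s^2)$, so
\[
4\Delta Q(z)=\partial_s^2R+\kappa\,\partial_sR+O(s^2)=4q+(6R_3+4q\kappa)s+O(s^2).
\]
Hence $R_3=\frac23q(\lambda-\kappa)$, and
\[
\xi(z)=\sqrt{2q}\,s\Big(1+\frac{\lambda-\kappa}6s+O(s^2)\Big),\qquad
\frac{\sqrt{\Delta Q(z)}}{\sqrt2\,\xi(z)}=\frac1{2s}+\frac\lambda6+\frac\kappa{12}+O(s).
\]
By \eqref{T0}, the limit \eqref{Theta} exists and
\[
\frac{2\pi\,\omega(p)T_{0,\alpha}(p,p)}{\sqrt q}=\Theta_\alpha(p)-\frac\kappa3-\frac\lambda6.
\]
Now let $s=t/\sqrt{2Nq}$. Then $\sqrt N\xi(z)=t+(\lambda-\kappa)t^2/(6\sqrt{2Nq})+O(1/N)$. Up to $O(1)$, the two terms of \eqref{dens} are
\[
\frac{Nq}2\erfc t+\sqrt{Nq}\Big(\frac{\lambda t\erfc t}{2\sqrt2}+\frac{e^{-t^2}}{\sqrt{2\pi}}\frac{(\kappa-\lambda)t^2}6\Big)
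\quad\text{and}\quad
\sqrt{Nq}\,\frac{e^{-t^2}}{\sqrt{2\pi}}\Big(\Theta_{N\tau}(p)-\frac\kappa3-\frac\lambda6\Big).
\]
Their sum is the stated expression.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T4}]
The functional $f\mapsto\lim_{z\to\infty}zf(z)$ on $H^2_\alpha$ is represented by $\nu_\alpha F_\alpha$. Thus $\lim_{w\to\infty}\bar w\Sz_\alpha(z,w)=\nu_\alpha F_\alpha(z)$. Testing with $E(z)/(z-\zeta_1)$ shows that $\nu_\alpha\ge c$.

The set $\Omega$ contains a compact product neighbourhood of $\overline U\times\{\infty\}$. Divide \eqref{main1} by the exponential and extract the coefficient of $1/\bar w$ at $\infty$ by Cauchy's formula. This gives a complete expansion
\[
(2\pi N)^{-1/2}e^{-N\ell/2}\varkappa_{N-1,N}\,p_{N-1,N}(z)e^{-Ng(z)}=\nu_{N\tau}F_{N\tau}(z)+\cdots.
\]
Its coefficient of $1/z$ is a complete expansion $(2\pi N)^{-1/2}e^{-N\ell}\varkappa_{N-1,N}^2=\nu_{N\tau}^2+\cdots$. It remains to divide the first expansion by the square root of the second.
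\end{proof}

\section{Contour deformation and fine asymptotic behaviours}\label{S3}

We now prove Proposition~\ref{P}. From here on, $\alpha\in\T$ is arbitrary and unrelated to $N$.

\subsection{The contour deformation}

Let $f\in\HH$ and let $F$ be holomorphic on $\Sigma^{4\eps}$. For fixed $|y|<\eps$, the function
\[
\zeta\mapsto f(\zeta+iy)\,\overline{F(\bar\zeta+iy)}\,W(\zeta+iy,\bar\zeta+iy)
\]
is holomorphic and periodic. Move $\zeta$ from $\R$ to $\R+is$. With $z=x+iy$, Cauchy's theorem gives on each collar
\begin{equation}\label{shift}
\int f(z)\overline{F(z)}W(z)\,dx=\int f(z+is)\,\overline{F(z-is)}\,W(z+is,z-is)\,dx.
\end{equation}
We use this for $s=-y$ and for $s=2\eps$. In both cases the arguments stay in the domains of $f$, $F$ and $W$ during the deformation.

The weight keeps its Gaussian decay under this shift, since $R(z+is,z-is)=y^2\varrho(z+is,z-is)$. By \eqref{pos}, $|W(z+is,z-is)|\le C\sqrt Ne^{-cNy^2}$. The choice $s=2\eps$ therefore gives
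\begin{equation}\label{smooth}
|\langle f,F\rangle|\le C\sup_{\eps<y<3\eps}|f|\,\sup_{-3\eps<y<-\eps}|F|,
\end{equation}
where the suprema run over all collars. The choice $s=-y$ gives
\begin{equation}\label{gram}
\langle f,F\rangle=\int_\Sigma f\,\overline{\mathcal G_NF}\,dx,\qquad\mathcal G_NF(x):=\int_{-\eps}^\eps F(x+2iy)W(x+2iy,x)\,dy.
\end{equation}

\subsection{Asymptotic behaviour away from the boundary}

Let $\Pi$ be the orthogonal projection of $L^2(\Sigma,\mu|dz|)$ onto $H^2_0$. In this subsection, $\mu(z):=m(z,\bar z)\sqrt{2/\varrho(z,\bar z)}$ denotes the holomorphic continuation of $\mu|_\Sigma$. It satisfies $c\le|\mu|\le C$ on $\Sigma^r$.

\begin{lem}\label{LPi}
If $\phi$ is holomorphic on $\Sigma^r$, then $\Pi\phi$ extends holomorphically to $U^r$, and $\sup_{U^t}|\Pi\phi|\le C_t\sup_{\Sigma^t}|\phi|$ for $0<t<r$.
\end{lem}

\begin{proof}
In the original variable, put
\[
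\psi(z):=\frac1{2\pi i}\int_\Sigma\frac{\overline{(\phi-\Pi\phi)(\zeta)}}{\zeta-z}\,\mu(\zeta)\,|d\zeta|.
\]
For $z\notin\overline U$ the function $1/(\zeta-z)$ belongs to $H^2_0$, so $\psi(z)=0$. The Cauchy integral of an $L^2$ density has $L^2$ boundary values on both sides, and their difference is the density (see e.g.\ \cite{Bell}). Hence the boundary values of $\psi$ on $\Gamma$ from $U$ satisfy $\gamma'\psi=\overline{(\phi-\Pi\phi)}\,\mu$. In the coordinate of a collar of $\Gamma$, the function
\[
\phi(z)-\overline{\gamma'(\bar z)\,\psi(\gamma(\bar z))}\big/\mu(z),\qquad-r<y<0,
\]
is thus holomorphic and has the same $L^2$ boundary values on $y=0$ as $\Pi\phi$. By Morera's theorem it continues $\Pi\phi$. On $y=t$ we have $|\psi|\le C_t\|\phi\|_{L^2(\Sigma)}$. This bounds the continuation on $y=-t$, and the maximum principle finishes the proof.
\end{proof}

\begin{lem}\label{Lint}
Let $D$ be a closed disc in $(U\cap\C)\setminus\overline{\Sigma^r}$. There are functions $s_j$, bounded uniformly in $\alpha$ and with $s_0$ as in \eqref{s0}, such that $\KK=\sum_{j<M}N^{-j}s_j+O(N^{-M})$ on $D\times D$ for every $M$.
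\end{lem}

\begin{proof}
For $F$ holomorphic on $\Sigma^r$, put $\Xi(y,t):=F(x+2iy)\,m(x+2iy,x)\,e^{-t^2\varrho(x+2iy,x)}$. Then
\[
\mathcal G_NF(x)=\sqrt{\frac2\pi}\int_{|t|<\eps\sqrt N}\Xi(t/\sqrt N,t)\,dt.
\]
For $|y|\le\eps$ we have $|\partial_y^n\Xi|\le C_n(1+t^{2n})e^{-ct^2}\sup_{\Sigma^{3\eps}}|F|$. Apply Taylor's formula in the first argument. The odd terms integrate to zero, and we get
\begin{equation}\label{lap}
\mathcal G_NF=\mu\sum_{j<M}N^{-j}\DD_jF+O\Big(N^{-M}\sup_{\Sigma^{3\eps}}|F|\Big),\qquad
\DD_jF:=\frac1\mu\sqrt{\frac2\pi}\int_\R\frac{t^{2j}}{(2j)!}\,\partial_y^{2j}\Xi(0,t)\,dt.
\end{equation}
Here $\DD_0$ is the identity. Each $\DD_j$ is a differential operator whose coefficients, by \eqref{pos}, are holomorphic and bounded on $\Sigma^r$.

Fix $w\in D$. Define $\phi_w:=\mu^{-1}\,\overline{\gamma'/(2\pi i(\gamma-w))}$ on $\Gamma$ and $\phi_w:=0$ on $\Lambda$. This function has a bounded holomorphic extension to $\Sigma^r$. Cauchy's formula says that $f(w)=(f,\phi_w)_\mu$ for $f\in H^2_0$, so $s_0(\cdot,w)=\Pi\phi_w$. Define recursively
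\begin{equation}\label{rec}
s_n(\cdot,w):=-\Pi\sum_{j=1}^n\DD_js_{n-j}(\cdot,w),\qquad n\ge1.
\end{equation}
By Lemma~\ref{LPi} and Cauchy's estimates, each $s_n(\cdot,w)$ is holomorphic on $U^r$ and bounded on $U^t$ for every $t<r$, uniformly in $w$ and $\alpha$.

Thus $F:=\sum_{n<M}N^{-n}s_n(\cdot,w)$ lies in $\HH$. Since $\HH\subset H^2_0$, formulas \eqref{gram}, \eqref{lap} and \eqref{rec} give
\[
\langle f,F\rangle=f(w)+O\big(N^{-M}\sup\nolimits_\Sigma|f|\big),\qquad f\in\HH.
\]
Take $f=\KK(\cdot,z)$ with $z\in D$. By Lemma~\ref{Lpt}, we get $F(z)=\KK(z,w)+O(N^{1/2-M})$. Using this with $M+1$ in place of $M$ proves the lemma.
\end{proof}

\subsection{The local Bergman kernel}

The next lemma is a version of the local Bergman kernel construction of \cite{BBS}. The exponentially small remainder for analytic weights is known, see \cite{RSV,DHS}. We include a short one-variable proof of the form we need, based on a $\bp$-ansatz similar to that of \cite{He}.

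Fix a smooth $\chi_0:\R\to[0,1]$, equal to $1$ on $[-r,r]$ and supported in $[-2r,2r]$. For $w\in\Gamma^{\eps/4}$, define $\beta_w$ on $\Sigma^{4\eps}$ by
\[
\beta_w(z):=\chi_0\big(x(z)-x(w)\big)B(z,w)
\]
on the collar containing $w$, and by $\beta_w:=0$ on the other collars. Here $B$ is given by \eqref{B}.

\begin{lem}\label{Lberg}
There is a function $b_N$, independent of $\alpha$ and holomorphic in $(z,\bar w)$ on the bidiscs $|z-x_0|,|w-x_0|<4r$ along $\Gamma$, with the following properties. It has a complete uniform expansion in $1/N$ with bounded coefficients and leading term $\Delta Q(z,w)/\omega(z,w)$. For all small $\eta$,
\begin{equation}\label{repr}
f(w)=\langle f,\beta_w\rangle+O(e^{-cN})\|f\|,\qquad f\in\HH,\quad w\in\Gamma^\eta.
\end{equation}
\end{lem}

\begin{proof}
We work in the collar coordinate, with functions holomorphic in $(z,w,\bar t)$. Put $\vartheta:=R(z,t)-R(w,t)$ and $h:=\bp_t\vartheta/(z-w)$. By \eqref{pos}, $\re h\ge c$. Define
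\[
A_0(w,t):=\frac{h(w,w,t)}{m_0(w,t)},\qquad\Psi_0:=\frac{A_0(w,t)m_0(z,t)}h,
\]
and, for $j\ge1$,
\[
L_j:=\frac{\bp_t\Psi_{j-1}}{z-w},\qquad A_j(w,t):=-\frac{L_j(w,w,t)}{m_0(w,t)},\qquad\Psi_j:=\frac{A_j(w,t)m_0(z,t)+L_j}h.
\]
On $z=w$ we have $\Psi_0=1$ and $\Psi_j=0$ for $j\ge1$. By induction, the quotients $L_j$ have no pole. The factors $\gamma'$ cancel in $A_0$, so $A_0$ is the polarisation of $\Delta Q/\omega$.

Let $|\cdot|_s$ be the supremum over $|z-x_0|\le8r$, $|w-x_0|\le4r$, $|t-x_0|\le s$. By the maximum principle in $z$, division by $z-w$ costs at most a factor $1/(4r)$. Cauchy's estimate in $t$ then gives
\[
|L_j|_s+|A_j|_s+|\Psi_j|_s\le\frac C{s'-s}|\Psi_{j-1}|_{s'},\qquad s<s'\le8r.
\]
Going from $8r$ to $4r$ in $j$ equal steps, we find $|L_j|_{4r}+|A_j|_{4r}+|\Psi_j|_{4r}\le(C_1j)^j$ for a constant $C_1$. Set
\[
J:=\lfloor N/(eC_1)\rfloor,\qquad A:=\sum_{j<J}N^{-j}A_j,\qquad\Psi:=\sum_{j<J}N^{-j}\Psi_j,\qquad b_N(z,w):=\overline{A(w,z)}.
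\]
For $M\le j\le J$ we have $(C_1j/N)^j\le N^{-M}(C_1j)^Me^{M-j}$. So $A$ and $\Psi$ are bounded, and $b_N$ has the stated expansion. The recursion telescopes to
\[
\frac{\bp_t(\Psi e^{-N\vartheta})}{z-w}=\big(-NA(w,t)m_0(z,t)+N^{1-J}L_J\big)e^{-N\vartheta},\qquad N^{1-J}L_J=O(e^{-cN}).
\]

Now set $t=z$ and apply the Cauchy--Pompeiu formula to $Ef\Psi e^{-N\vartheta}$ on the disc $D_w:=\{|z-w|<\eps/4\}$. This gives
\[
E(w)f(w)=\frac1{2\pi i}\int_{\partial D_w}\frac{Ef\Psi e^{-N\vartheta}}{z-w}\,dz+\int_{D_w}Ef\,\big(NA(w,z)m_0(z)+O(e^{-cN})\big)e^{-N\vartheta}\,\frac{dx\,dy}\pi.
\]
The term containing $A$ equals $E(w)\langle f,1_{D_w}\beta_w\rangle$. By \eqref{R2},
\[
|e^{-N\vartheta}|=|e^{NR(w,z)}|e^{-NR(z)}\le e^{-NR(z)/2}\,e^{NR(w)/2}\,e^{-cN|z-w|^2}.
\]
Estimate the boundary integral by Lemma~\ref{Lpt}. Estimate the remainder term and $\langle f,(1-1_{D_w})\beta_w\rangle$ by the Cauchy--Schwarz inequality. All three are $O(e^{-cN+NR(w)/2})\|f\|$. Since $R(w)\le C\eta^2$, we obtain \eqref{repr}.
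\end{proof}

\subsection{Polynomial bounds in a fixed neighbourhood}

Inside the droplet, Lemma~\ref{Lpt} only gives an exponentially large bound for $\KK$. We show that all this growth comes from $\beta_w$.

\begin{lem}\label{Lpoly}
There is $\eta\in(0,\eps/4)$ such that, uniformly for $z\in U^\eta$ and $w\in\Gamma^\eta$,
\[
\KK(z,w)=O(N^{5/2})+\begin{cases}\beta_w(z)&\text{if $z\in\Gamma^\eta$ and $y(z)+y(w)<0$},\\0&\text{otherwise}.\end{cases}
\]
\end{lem}

\begin{proof}
Fix $w\in\Gamma^\eta$ and put $y_0:=-y(w)$. The Cauchy integrals below are taken in the original variable.

We first make $\beta_w$ holomorphic. By \eqref{R1} and the choice of $\eps$, we have $\bp\beta_w=O(e^{-cN})$ on $\Sigma^{4\eps}$. Hence
\[
\beta(z):=\beta_w(z)-\int_{\Sigma^{4\eps}}\frac{\bp\beta_w(\zeta)}{z-\zeta}\,dA(\zeta)
\]
is holomorphic on $\Sigma^{4\eps}$, and $\beta=\beta_w+O(e^{-cN})$ uniformly. So \eqref{repr} holds with $\beta$ in place of $\beta_w$. By \eqref{R1} again, $|\beta|\le C\sqrt N$ where $|y-y_0|\le N^{-1/2}$.

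Next we split $\beta$. For $|t|<4\eps$, let $\Gamma(t)$ be the system of curves $y=t$ in $\Gamma^{4\eps}$, and put
\[
I_t(z):=\frac1{2\pi i}\int_{\Gamma(t)}\frac{\beta(\zeta)}{\zeta-z}\,d\zeta.
\]
For $z\in U^{4\eps}$, define $G(z):=I_t(z)$, where $t<y(z)$ if $z\in\Gamma^{4\eps}$ and $t$ is arbitrary otherwise. By Cauchy's theorem, $G$ is well defined and holomorphic on $U^{4\eps}$, and $G\in\HH$. Put $H:=\beta-G$ on $\Sigma^{4\eps}$. By Cauchy's formula, $H(z)=-I_t(z)$ if $z\in\Gamma^{4\eps}$ and $t>y(z)$. Choosing $t=y_0+N^{-1/2}$ for $H$ and $t=y_0-N^{-1/2}$ for $G$, we get
\begin{equation}\label{GH}
|H|\le CN\ \text{ on }\Gamma^{4\eps}\cap\{y<y_0\},\qquad|G|\le CN\ \text{ on the rest of }U^{4\eps}.
\end{equation}
On the collars of $\Lambda$ we have $H=-G+O(e^{-cN})$. Since $y_0>-\eps$, it follows that $|H|\le CN$ for $-3\eps<y<-\eps$ in every collar.

Let $X:=U\setminus\Gamma^\eps$. The deformation estimate \eqref{smooth} gives $|\langle f,H\rangle|\le CN\sup_X|f|$ for $f\in\HH$. Apply \eqref{repr} to $f=\KK(\cdot,z)$ with $z\in U^\eta$, and note that $\langle f,G\rangle=\overline{G(z)}$. By \eqref{pt}, the error in \eqref{repr} is $O(N^{1/4}e^{-cN+C\eta^2N})$. We fix $\eta$ so small that this is bounded. Then
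\begin{equation}\label{boot}
|\KK(z,w)-G(z)|\le CN\sup_{\zeta\in X}|\KK(\zeta,z)|+C,\qquad z\in U^\eta.
\end{equation}

We use \eqref{boot} twice. First let $z\in X$. The supremum is $O(\sqrt N)$ by Lemma~\ref{Lpt}, and $G(z)=O(N)$ by \eqref{GH}. So $\KK=O(N^{3/2})$ on $X\times\Gamma^\eta$. The same bound holds on $X\times U$ by Lemma~\ref{Lpt}, and hence on $X\times U^\eta$.

Now let $z\in U^\eta$ be arbitrary. We have just shown that the supremum in \eqref{boot} is $O(N^{3/2})$. Therefore $\KK(z,w)=G(z)+O(N^{5/2})$. The lemma follows from \eqref{GH} and $G=\beta-H$.
\end{proof}

\subsection{Propagation of the expansion}

\begin{lem}\label{Lprop}
Let $\mathcal O$ be a connected complex manifold and $\mathcal O_0\Subset\mathcal O$ a coordinate ball. Let $f_N$ be holomorphic on $\mathcal O$, with $|f_N|\le CN^a$ for some $a\ge0$. Suppose that there are bounded functions $\phi_j$ on $\mathcal O_0$ such that
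\[
f_N=\sum_{j<M}N^{-j}\phi_j+O(N^{-M})
\]
uniformly on $\mathcal O_0$, for every $M$. Then the $\phi_j$ extend holomorphically to $\mathcal O$, and the expansion holds uniformly on compact subsets of $\mathcal O$. If the hypotheses are uniform in a parameter, so are the expansion and the local bounds on the $\phi_j$.
\end{lem}

\begin{proof}
Let $\mathcal O_0\subset\mathcal O_1\Subset\mathcal O$, with $\mathcal O_1$ open and connected. Hadamard's three circles theorem, applied along chains of balls, gives $\theta\in(0,1)$ such that
\begin{equation}\label{three}
\sup_{\mathcal O_1}|f|\le\big(\sup_{\mathcal O_0}|f|\big)^\theta\big(\sup_{\mathcal O}|f|\big)^{1-\theta}
\end{equation}
for all bounded holomorphic $f$ on $\mathcal O$.

Fix $j$ and an integer $M>(j+a)/\theta$. By Vandermonde's determinant, there are numbers $e_1,\dots,e_M$ with $\sum_ie_i\,i^{-l}=\delta_{jl}$ for $0\le l<M$. The function $\tilde f_N:=N^j\sum_ie_if_{iN}$ is $O(N^{j+a})$ on $\mathcal O$, and equals $\phi_j+O(N^{j-M})$ on $\mathcal O_0$. By \eqref{three}, $\tilde f_{2N}-\tilde f_N=O(N^{j+a-\theta M})$ on $\mathcal O_1$. Hence $\tilde f_{2^n}$ converges uniformly on $\mathcal O_1$ to a bounded holomorphic extension of $\phi_j$. As $\mathcal O_1$ is arbitrary, $\phi_j$ extends to $\mathcal O$.

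Now use \eqref{three} with $\mathcal O$ replaced by a connected open set $\mathcal O_2$ such that $\mathcal O_1\Subset\mathcal O_2\Subset\mathcal O$. It gives $f_N-\sum_{j<M'}N^{-j}\phi_j=O(N^{a-\theta'M'})$ on $\mathcal O_1$, with $\theta'>0$ independent of $M'$. Given $M$, take $M'\ge(M+a)/\theta'$ and discard the terms with $j\ge M$. All constants depend only on the domains and on the constants in the hypotheses.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{P}]
We apply Lemma~\ref{Lprop} in the variables $(z,\bar w)$, with $\alpha$ as the parameter.

(i) Let $w_0\in\Gamma$ and $z_0\in\overline U\setminus\{w_0\}$, and consider a small bidisc around $(z_0,w_0)$. If $z_0\in U$, only the second case of Lemma~\ref{Lpoly} occurs there. If $z_0\in\Gamma$, then at each point either $\beta_w(z)=0$ or the right-hand side of \eqref{R1} is negative, so $|\beta_w(z)|\le C\sqrt N$. In both cases $|\KK|\le CN^{5/2}$ on the bidisc, with $C$ independent of $(z_0,w_0)$.

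Let $\mathcal O$ be the union of $U\times U$, these bidiscs, and their images under $(z,w)\mapsto(w,z)$. It is connected and contains the required set. By Hermitian symmetry and Lemma~\ref{Lpt}, $|\KK|\le CN^{5/2}$ on $\mathcal O$. Lemmas~\ref{Lint} and \ref{Lprop} now give (i).

(ii) Let $\mathcal O$ be a bidisc $|z-x_0|,|w-x_0|<\eta$ along $\Gamma$. There $\beta_w(z)=B(z,w)$, $|B|\le C\sqrt N|e^{N\xi^2}|$, and
\[
\xi(z,w)=\tfrac12\big(y(z)+y(w)-i(x(z)-x(w))\big)\sqrt{\varrho(z,w)},\qquad|\arg\sqrt\varrho|<\pi/4.
\]
We use the identities
\begin{equation}\label{erfc}
e^{\zeta^2}\erfc\zeta=\frac2{\sqrt\pi}\int_0^\infty e^{-s^2-2s\zeta}\,ds,\qquad\erfc\zeta+\erfc(-\zeta)=2.
\end{equation}
They imply $\frac12B\erfc(\sqrt N\xi)=1_{\{\re\xi<0\}}B+O(\sqrt N)$. If $\re\xi^2>0$, then $\re\xi$ and $y(z)+y(w)$ have the same sign. If $\re\xi^2\le0$, then $B=O(\sqrt N)$. In either case Lemma~\ref{Lpoly} gives
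\[
f_N:=\KK-\tfrac12B\erfc(\sqrt N\xi)=O(N^{5/2})\quad\text{on }\mathcal O.
\]
Let $\mathcal O_0$ be a small ball around a point $(z_1,z_1)\in\mathcal O$ with $z_1\in U$, so that $\re\xi\ge c$ on it. There $\KK$ has a complete expansion by (i). Expanding $e^{-s^2}$ in \eqref{erfc} shows that $\sqrt Ne^{N\xi^2}\erfc(\sqrt N\xi)$ has a complete expansion in $1/N$, with leading term $1/(\sqrt\pi\,\xi)$. So $f_N$ has a complete expansion on $\mathcal O_0$, and its leading term is \eqref{T0} divided by $E(z)\overline{E(w)}$. Lemma~\ref{Lprop} and the compactness of $\Gamma$ give (ii).

(iii) Let $\eta'\le\eta/4$. By the maximum principle in $\bar w$, we may assume that $w\in\partial U^{\eta'}$. Since $y(z)\le-\eta/2$, Lemma~\ref{Lpoly} and \eqref{R2} give
\[
|\KK(z,w)|^2e^{-NR(z)}\le CNe^{C\eta'^2N-c\eta^2N}+CN^5e^{-c\eta^2N}.
\]
This is $O(e^{-cN})$ for all small $\eta'$.
\end{proof}

\appendix

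\section{The exactly solvable case of the lemniscate archipelago}\label{App}

Consider \eqref{lemn}, where $c$ again denotes the point charge, and write $u=z^d-a$ and $v=w^d-a$. The droplet is $\{|u|\le1\}$, see \cite{BM}. On $U=\{|u|>1\}$ we have $\check Q=\frac1d(1+\log|u|^2)<Q$, and $\Delta Q=d|z|^{2d-2}$ is positive on $\Gamma$. So (A1)--(A4) hold with $\Lambda=\emptyset$, $\tau=(\frac1d,\dots,\frac1d)$ and $e^{Ng}=e^{N/(2d)}u^{N/d}$.

Elements of $H^2_{N\tau}$ have the form $u^{-N/d}\phi(z)$, with $\phi$ single-valued and $\phi=O(|z|^{N-1})$ at $\infty$. Rotation by $2\pi/d$ gives the orthogonal decomposition $\phi=\sum_{l=0}^{d-1}z^l\phi_l(u)$. Here $\phi_l$ is holomorphic for $1<|u|<\infty$ and $\phi_l=O(|u|^{n_l-1})$, where $n_l:=\lceil(N-l)/d\rceil$. By \eqref{Hnorm}, the $l$-th term has squared norm
\[
\frac1{\sqrt d}\int_{|u|=1}|\phi_l(u)|^2|u+a|^{2c_l}\,|du|,\qquad c_l:=\frac{c+l+1}d-1.
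\]
On the unit circle $|u+a|=|a+1/u|$, and $a+1/u$ has positive real part for $|u|\ge1$. Hence the functions $\phi=d^{1/4}(2\pi)^{-1/2}z^l(a+1/u)^{-c_l}u^j$, with $0\le l<d$ and integers $j<n_l$, give an orthonormal basis. Summing the geometric series, we find
\begin{equation}\label{Slem}
(u\bar v)^{N/d}\,\Sz_{N\tau}(z,w)=\frac{\sqrt d}{2\pi}\,\frac1{u\bar v-1}\sum_{l=0}^{d-1}\frac{(z\bar w)^l(u\bar v)^{n_l}}{(a+1/u)^{c_l}(a+1/\bar v)^{c_l}}.
\end{equation}

If $d$ divides $N$, then all $n_l$ equal $N/d$. The leading term of \eqref{main1} is then the sum from which the closed formula in \cite[Theorem 1.3]{BY} is derived. That theorem is stated for separated points outside the limiting curve of zeros, a range that reaches deep into the droplet. We make no claim about the largest possible $\Omega$. It must in any case avoid the poles of \eqref{Slem} on $u\bar v=1$.

The other residues of $N$ behave differently. Take $d=2$ and the boundary points $z=\sqrt{a+1}$ and $w=\sqrt{a-1}$, so that $u=1$ and $v=-1$. The sum in \eqref{Slem} equals $(a^2-1)^{-c_0}\big((-1)^{n_0}+(-1)^{n_1}\big)$. By Theorem~\ref{T1}, $|K_N(z,w)|$ has order $\sqrt N$ for even $N$, and is $O(N^{-1/2})$ for odd $N$.

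\end{document}
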